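\documentclass[reqno]{amsart}
\usepackage{amsmath,amsthm,amssymb,mathrsfs}
\usepackage[margin=1.15in]{geometry}
\usepackage{hyperref}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{prop}[theorem]{Proposition}
\newtheorem{cor}[theorem]{Corollary}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{assumption}[theorem]{Assumption}
\numberwithin{equation}{section}
\newcommand{\Q}{\mathbb Q}
\newcommand{\Z}{\mathbb Z}
\newcommand{\C}{\mathbb C}
\newcommand{\F}{\mathbb F}
\newcommand{\B}{\mathbb B}
\newcommand{\cO}{\mathcal O}
\newcommand{\cS}{\mathcal S}
\newcommand{\cX}{\mathcal X}
\newcommand{\cZ}{\mathcal Z}
\newcommand{\cJ}{\mathcal J}
\newcommand{\fm}{\mathfrak m}
\newcommand{\fn}{\mathfrak n}
\DeclareMathOperator{\As}{As}
\DeclareMathOperator{\Frob}{Frob}
\DeclareMathOperator{\Gal}{Gal}
\DeclareMathOperator{\GL}{GL}
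\DeclareMathOperator{\Hom}{Hom}
\DeclareMathOperator{\NS}{NS}
\DeclareMathOperator{\Nrd}{Nrd}
\DeclareMathOperator{\Pic}{Pic}
\DeclareMathOperator{\Sel}{Sel}
\DeclareMathOperator{\Sh}{Sh}
\DeclareMathOperator{\gr}{gr}
\DeclareMathOperator{\loc}{loc}
\DeclareMathOperator{\ord}{ord}
\DeclareMathOperator{\Sha}{Sha}

\title[The BSD conjecture for Asai twists]{Hirzebruch--Zagier classes modulo $p$ and the Birch--Swinnerton-Dyer conjecture for Asai twists over totally real fields}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
Let $E$ be a modular elliptic curve without complex multiplication over a totally real field $F$. Let $\rho$ be an irreducible orthogonal Artin representation of $F$ which is the Asai transfer of a totally odd two-dimensional representation of a totally real quadratic extension. If $\rho$ has insoluble image, or if $F=\Q$, we prove that $L(E,\rho,1)\neq0$ forces the vanishing of the $\rho$-part of the Mordell--Weil group, and of the $p$-Selmer group for a positive density of primes $p$. In particular, the rank of $E$ cannot grow in an $S_5$-quintic extension of signature $(1,2)$ unless the analytic rank does.
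\end{abstract}

\maketitle

\section{Introduction}

The aim of this article is to prove the rank zero case of the equivariant Birch--Swinnerton-Dyer conjecture for twisted triple products of weight $(2,1,1)$ over an arbitrary totally real field. Over $\Q$, statements of this kind are the main motivation for the $p$-adic Gross--Zagier formulae of Blanco-Chac\'on--Fornea \cite{BF} and Huang--Kazi \cite{HK}, which relate twisted triple product $p$-adic $L$-functions to Hirzebruch--Zagier cycles.

For $E/\Q$, the implication ``$L(E,\rho,1)\ne0\Rightarrow$ the $\rho$-part of the Mordell--Weil group vanishes'' was proved by Kato \cite{Kat} for characters, by Bertolini--Darmon--Rotger \cite{BDR} for odd two-dimensional $\rho$, and by Darmon--Rotger \cite{DR} for self-dual tensor products of two such representations. Fornea and Jin \cite{FJ} treat Asai representations of real quadratic fields. They impose conditions on the conductors and assume a conjecture on the integral cohomology of Hilbert modular surfaces, a proof of which, they report, has been announced by Sangiovanni and Skinner. The arguments of \cite{DR,FJ} do not bound Tate--Shafarevich groups. They are also tied to $\Q$. Over a larger field, a reciprocity law for cycles on Shimura curves sees $L$-values that are unbalanced at one real place, whereas weight $(2,1,1)$ is unbalanced at all of them. Over a general totally real field, the results we know of concern twists with soluble image, such as those induced from ring class characters of CM extensions \cite{Lon,Nek12}.

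Throughout, $F$ is a totally real field, $E/F$ is a modular elliptic curve without complex multiplication over $\bar F$, and
\[
\rho\colon G_F\longrightarrow \mathrm O_4(\C)
\]
is an irreducible Artin representation such that \emph{$\det\rho\neq1$ and every complex conjugation has trace zero}. Let $L$ and $F_\rho$ be the fields cut out by $\det\rho$ and $\rho$. We will see that $\rho$ is the Asai representation of a weight one Hilbert modular form over $L$. Hence $L(E,\rho,s)$ is a twisted triple product $L$-function, holomorphic at $s=1$.

Let $\mathcal P$ be the set of rational primes $p$ that split completely in $L$, are unramified in $F_\rho$, and satisfy $\rho(\Frob_v)^2\ne1$ for every place $v\mid p$ of $F$. If $\mathcal P$ is non-empty, it has positive density. For $p\nmid[F_\rho:F]$ and a finite $\F_p[\Gal(F_\rho/F)]$-module $M$, we write $M^\rho=0$ if no reduction of $\rho$ at a place above $p$ occurs in $M\otimes\bar\F_p$. Our main results are the following.

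\begin{theorem}\label{thm:A}
Suppose that $L(E,\rho,1)\neq0$. Then $\Sel_p(E/F_\rho)^\rho=0$ for all $p\in\mathcal P$ outside a set of density zero.
\end{theorem}

\begin{theorem}\label{thm:B}
Suppose that $\rho$ has insoluble image, or that $F=\Q$, or more generally that $\mathcal P\neq\emptyset$. If $L(E,\rho,1)\neq0$, then
\[
\Hom_{G_F}\big(\rho,\,E(F_\rho)\otimes\C\big)=0,
\]
and $\Sha(E/F_\rho)[p]^\rho=0$ for a set of primes $p$ of positive density.
\end{theorem}

\begin{cor}\label{cor:C}
Let $K/F$ be a quintic extension whose Galois closure has group $S_5$, such that $K$ has exactly one real place above each real place of $F$. If $\ord_{s=1}L(E/K,s)=\ord_{s=1}L(E/F,s)$, then $E(K)$ and $E(F)$ have the same rank, and $\Sha(E/F)[p^\infty]\cong\Sha(E/K)[p^\infty]$ for a set of primes $p$ of positive density. In particular, if $L(E/K,1)\neq0$, then $E(K)$ is finite.
\end{cor}

There is no condition on the conductors of $E$ and $\rho$, on local signs, or on the degree of $F$. We do not treat curves with complex multiplication, reducible $\rho$, or the untwisted case $\det\rho=1$.

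The proof uses no $p$-adic $L$-function and no $p$-adic family. It has three main ingredients.

First, we reduce the weight one form modulo $p$ and evaluate it at supersingular points, as in Serre's letters \cite{Ser96} (see also \cite{Howe,DHRV}). This commutes with diagonal restriction. It therefore turns the unbalanced period into a period on a \emph{totally definite} quaternion algebra ramified above $p$, at all real places at once. Level raising at primes inert in $L$ then produces Hirzebruch--Zagier classes with coefficients in $\rho\otimes E[p]$, and two reciprocity laws for them. This step is modelled on Liu's work in parallel weight two \cite{Liu} and relies on the geometry of Tian--Xiao \cite{TX16,TX19}.

Second, we determine the local behaviour of these classes at $p$, where our Shimura varieties are uniformised by the first Drinfeld covering. This is done in \S\ref{ss:p} by a computation of $p$-adic nearby cycles.

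Third, we deal with companion forms. If $E[p]$ is split at a place above $p$, there are extra congruences on the definite algebra, and the period need not be primitive. It is not known that one can choose $p$ so as to avoid this. We show that on the companion part our classes satisfy a local condition that is smaller than self-dual. An induction in the style of Bertolini--Darmon \cite{BD} and Howard \cite{How} then forces that part to vanish.

\medskip
\noindent\textbf{Notations.}
We write $\Frob$ for arithmetic Frobenius, $\omega$ for the mod $p$ cyclotomic character, $\F=\bar\F_p$, and $\hat B$ for the finite adeles of an algebra $B$. The Artin map sends uniformisers to geometric Frobenius elements. The spherical Hecke operators are $T_{\mathfrak l}$ and the central operators $\langle\mathfrak l\rangle$. The Galois representation $r_\pi$ of an eigensystem $\pi$ is normalised so that geometric Frobenius has characteristic polynomial $X^2-T_{\mathfrak l}X+\mathrm N\mathfrak l\,\langle\mathfrak l\rangle$. Canonical models are normalised to match. Thus $\pi$ contributes $r_\pi$ to $H^1$ of a Shimura curve and, up to semisimplification, the tensor induction $\As(r_\pi)$ to $H^2$ of a quaternionic surface \cite{Rei,Nek18}. The group $G_F$ acts on a function $\mu\circ\Nrd$ in $H^0$ through $\mu|_{\mathbb A_F^\times}$.

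\section{Twisted triple product periods modulo \texorpdfstring{$p$}{p}}

\subsection{The Asai representation}

\begin{lemma}\label{lem:asai}
The field $L$ is totally real, and $\rho\cong\As(\varrho)$ for an irreducible totally odd Artin representation $\varrho\colon G_L\to\GL_2(\C)$ with $\det\varrho|_{\mathbb A_F^\times}=1$. Moreover, some $\sigma\notin G_L$ has eigenvalues $1,-1,a,a^{-1}$ on $\rho$ with $a^2\neq1$.
\end{lemma}

\begin{proof}
Complex conjugations have eigenvalues $1,1,-1,-1$, so $\eta=\det\rho$ is totally even. The group $\mathrm O_4(\C)$ is the quotient of $\{(g_1,g_2)\in\GL_2(\C)^2:\det g_1\det g_2=1\}\rtimes\Z/2$ by $\{(z,z^{-1})\}$. The obstruction to lifting $\rho$ lies in $H^2(G_F,\C^\times(\eta))=H^3(G_F,\Z(\eta))$. By Tate's theorem, this is a sum of copies of $H^3(\Z/2,\Z)=0$ indexed by the real places. A lift is the same as a representation $\varrho$ with $\As(\varrho)\cong\rho$ and $\det\varrho|_{\mathbb A_F^\times}=1$ (compare \cite{For}). At the two places above a real place of $F$, the trace condition says that $\varrho$ is odd at one, and the determinant condition that it is odd at both.

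Every element of $\mathrm O_4(\C)$ of determinant $-1$ has eigenvalues $1,-1,a,a^{-1}$. If we always had $a^2=1$, the non-trivial coset of $\rho(G_L)$ would consist of involutions. Then $\rho(G_L)$ would be abelian and $\rho$ reducible.
\end{proof}

\begin{lemma}\label{lem:P}
If $F=\Q$, or if $\rho$ has insoluble image, then $\mathcal P\ne\emptyset$.
\end{lemma}

\begin{proof}
Let $\tilde L$ be the Galois closure of $L$ over $\Q$. We need $\sigma\in G_{\tilde L}$ with $\rho(\gamma\sigma\gamma^{-1})^2\ne1$ for all $\gamma\in G_\Q$. If $F=\Q$, the non-abelian group $\rho(G_L)$ contains an element of order greater than $2$, and we are done. If $\rho$ has insoluble image, then $\varrho$ has projective image $A_5$. The image of $G_{\tilde L}$ is normal and contains complex conjugations, so it is all of $A_5$. The $G_\Q$-conjugates of this homomorphism, one for each kernel, give a surjection of $G_{\tilde L}$ onto a power of $A_5$. Take $\sigma$ of order $5$ in each factor.
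\end{proof}

\subsection{The complex period}

From now on we assume that $L(E,\rho,1)\neq0$. Let $\pi_E$ and $\pi_\varrho$ be the unitary cuspidal representations attached to $E$ and $\varrho$. The latter exists by \cite{PS}. For a quaternion algebra $B_0/F$, let $\zeta^*$ denote restriction of automorphic forms from $(B_0\otimes L)^\times$ to $B_0^\times$.

\begin{prop}\label{prop:period}
There are a totally indefinite quaternion algebra $B_0/F$ and a holomorphic form $g$ of parallel weight one on $(B_0\otimes L)^\times$, defined over $\bar\Q$ and belonging to the transfer of $\pi_\varrho$, such that the $\pi_E$-isotypic component $f$ of the weight two form $\zeta^*g$ is non-zero.
\end{prop}

\begin{proof}
By Jacquet's conjecture (\cite[Theorem 1.1]{PSP}, \cite{Ich}), there is a quaternion algebra $B_0$ such that the period over $B_0^\times$ is non-zero on the transfer of $\pi_\varrho\otimes\pi_E$. The archimedean components of $\pi_\varrho$ are not square integrable, so $B_0$ is split at all real places.

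At such a place the period gives an invariant trilinear form on modules $\mathcal D_1^\pm\otimes\mathcal D_1^\pm\otimes\mathcal D_2^\pm$ of extreme weights $\pm1,\pm1,\pm2$. It vanishes unless the signs are $(+,+,-)$ or $(-,-,+)$, and these two cases are exchanged by $\mathrm O(2)$. Since $\mathcal D_1^+\otimes\mathcal D_1^+=\bigoplus_{i\ge0}\mathcal D^+_{2+2i}$, it is determined by its value on extreme vectors. Thus $g$ may be taken holomorphic, and by linearity algebraic.
\end{proof}

The Shimura variety $\mathscr Y$ of $B_0^\times$ is a coarse moduli space of abelian varieties $A$ of dimension $2[F:\Q]$ with quaternionic multiplication and level structure. Let $\underline\omega$ be the determinant of the summand of $\omega_A$ cut out by an idempotent of rank one. Define $\mathscr Y_L$ and $\underline\omega_L$ similarly for $B_0\otimes L$. The map $\zeta$ is $A\mapsto A\otimes_{\cO_F}\cO_L$, and $\zeta^*\underline\omega_L=\underline\omega^2$. We regard $g$ and $f$ as sections of $\underline\omega_L$ and $\underline\omega^2$. For the Hecke action through level structures, they generate $\pi_\varrho\otimes|\det|^{1/2}$ and $\pi_E\otimes|\det|$. Their Galois representations are therefore $\varrho$ and $V_pE$.

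By real approximation, the Hecke translates of $f$ have no common zero. By noetherianity, finitely many translates $f_1,\dots,f_s$ have no common zero. We also fix a polynomial $\mathsf t$ in the spherical Hecke operators with $\mathsf t\,\zeta^*g=f$.

\subsection{The choice of \texorpdfstring{$p$}{p}}\label{ss:choice}

Put $m_\rho=[F_\rho:F]$ and fix an integer $N\ge1$. Let $\Sigma$ be a finite set of rational primes containing $2$, the primes ramified in $L$, those below the bad places of $E$, $\varrho$ and $B_0$, and those involved in the translates $f_i$. Let $U_\Sigma\subset(B_0\otimes L)_\Sigma^\times$ be a compact open subgroup fixing $g$, whose intersection with $B_{0,\Sigma}^\times$ fixes the $f_i$. We take it so small that all the levels below are neat. By Chevalley's theorem on units, after enlarging $\Sigma$ we may assume that
\begin{equation}\label{eq:units}
\text{every unit of $L$ lying in $U_\Sigma$ is a $2^N$-th power.}
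\end{equation}

\begin{assumption}\label{ass:p}
The prime $p$ satisfies the following conditions.
\begin{enumerate}
\item $p\in\mathcal P$, $p\notin\Sigma$, and $2^{N+1}\nmid p-1$.
\item For every $v\mid p$, we have $a_v(E)\ne0$ and $a_v(E)^{2m_\rho}\not\equiv1\pmod p$.
\item $p>4m_\rho+1$, and $p$ divides neither the order of the image of $\varrho$ nor the order of any ray class group of $F$ or $L$ of modulus supported on $\Sigma\cup\{\infty\}$.
\item $\Gal(F_\rho(E[p])/F_\rho)=\GL_2(\F_p)$, and $E$ has no point of order $p$ over any completion of $F_\rho$ above $\Sigma$.
\item At every place above $p$, the form $g$ and the operator $\mathsf t$ are integral, and the $f_i$ have no common zero on the special fibre of $\mathscr Y$.
\item The conclusion of Lemma \ref{lem:RT} below holds.
\end{enumerate}
\end{assumption}

Conditions (3)--(6) exclude only finitely many primes; for (4) this uses Serre's open image theorem \cite{Ser72}. That theorem also shows that the primes with $a_v(E)\in\{0,\pm1\}$ for some $v\mid p$ have density zero. Any other prime $p\le x$ violating (2) divides $a^{2m_\rho}-1$ for some integer $2\le|a|\le2\sqrt x$, and there are $O(\sqrt x\log x)$ such primes. Finally, the primes with $2^{N+1}\mid p-1$ have density $2^{-N}$. Since $N$ is arbitrary, it suffices to prove Theorem \ref{thm:A} under Assumption \ref{ass:p}.

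We fix such a prime $p$, a place of $\bar\Q$ above it, and a large finite field $k\subset\F$. Let $W$ be the reduction of $\rho$ over $k$, and put
\[
\bar r=E[p]\otimes k,\qquad V=\Hom(W,\bar r).
\]
Then $V$ is absolutely irreducible and $V\cong V^\vee(1)$. Let $\fn$ and $\fm$ be the maximal ideals of the Hecke algebras of $L$ and $F$ attached to $\bar\varrho$ and $\bar r$.

\subsection{Restriction to supersingular points}

Let $D/F$ be the totally definite quaternion algebra ramified at the places above $p$ and at the finite places where $B_0$ ramifies. It exists because $p$ splits completely in $F$. Put $D_L=D\otimes L$.

Let $A_0\in\mathscr Y(\F)$ be a supersingular point. Its algebra of endomorphisms commuting with the quaternionic action is $D$, and that of $A_0\otimes\cO_L$ is $D_L$. A level structure $\eta_0$ identifies $\hat D$ and $\hat B_0$ away from $p$. For $v\mid p$, the group $\cO_{D_v}^\times$ acts on the $v$-component of the cotangent space through a fundamental character $\chi_v$ of $\F_{p^2}^\times$. So $\cO_{D_L,p}^\times$ acts on the fibre of $\underline\omega_L$ through $\chi=\prod_{w\mid p}\chi_w$, where $\chi_w=\chi_v$ for $w\mid v$. The restriction of $\chi$ to $\cO_{D,p}^\times$ is $\prod_v\chi_v^2$, and we denote it also by $\chi$.

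Let $U\subset\hat D_L^\times$ be equal to $U_\Sigma$ at $\Sigma$, to the pro-$p$ Sylow subgroup of $\cO_{D_L,p}^\times$ at $p$, and maximal elsewhere. Put $\Sh_L=D_L^\times\backslash\hat D_L^\times/U$, and let $M_L$ be the $\chi$-isotypic part of the space of $k$-valued functions on $\Sh_L$, localised at $\fn$. The centre acts on the eigenspace $M_L[\fn]$ through a character.

\begin{prop}\label{prop:transfer}
There is $h_0\in M_L[\fn]$ whose restriction to $D^\times\backslash\hat D^\times$ has non-zero component at $\fm$.
\end{prop}

\begin{proof}
Trivialise the fibre of $\underline\omega_L$. For $x\in\hat D_L^\times$ trivial at $p$ and $u\in\cO_{D_L,p}^\times$, put
\[
g^D(xu)=\chi(u)\,g(A_0\otimes\cO_L,\eta_0x).
\]
The prime-to-$p$ self-isogenies of $A_0\otimes\cO_L$ leave this function invariant. By weak approximation it extends to a function on $\Sh_L$. The construction commutes with the prime-to-$p$ Hecke action, so $h_0=g^D$ lies in $M_L[\fn]$.

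The same construction applies to forms of weight two on $\mathscr Y$, and the restriction of $g^D$ to $\hat D^\times$ is $(\zeta^*g)^D$. Applying $\mathsf t$ gives $f^D$, which is killed by $\fm$. One of the translates $f_i$ does not vanish at $(A_0,\eta_0)$, so $f^D\ne0$.
\end{proof}

\subsection{Deformations of \texorpdfstring{$E[p]$}{E[p]}}

Let $r\colon G_F\to\GL_2(R)$ be the universal deformation of $\bar r$ to pro-Artinian local $k$-algebras, with no local conditions. We write $\fm$ also for the maximal ideal of $R$. The Hecke modules localised at $\fm$ that appear below come from reductions of lattices in spaces of automorphic forms, so they are $R$-modules. The ring $R$ is topologically generated by traces \cite{Car94}. Hence any map between these modules that commutes with almost all $T_{\mathfrak l}$ is $R$-linear.

For $v\mid p$, let $J_v\subset R$ be the closed ideal generated by the entries of the matrices
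\[
(r(\sigma)-\omega(\sigma))(r(\sigma')-1),\qquad\sigma,\sigma'\in I_v,
\]
and put $J=\sum_vJ_v$. Modulo $J_v$, the restriction of $r$ to $G_{F_v}$ is ordinary, with inertia acting by $\left(\begin{smallmatrix}\omega&*\\0&1\end{smallmatrix}\right)$. Since $a_v(E)^2\not\equiv1$, it is finite flat.

\begin{lemma}\label{lem:RT}
For all but finitely many $p$ satisfying Assumption \ref{ass:p}(1)--(3), the only finite quotient of $R/J$ over which $r$ is unramified outside $\Sigma\cup\{p\}$ is $k$.
\end{lemma}

\begin{proof}
It suffices to show that such a deformation to $k[\varepsilon]$ is trivial. Its determinant is $\omega$ by (3). For $u$ above $\Sigma$ and $p$ large we have $H^2(F_u,\mathrm{ad}^0\bar r)=0$, so all local classes at $u$ are unramified. Thus the deformation is minimally ramified, and flat at $p$.

Pass to a fixed soluble totally real extension of even degree over which $E$ is semistable. For large $p$, restriction is injective on $H^1$, the representation $\bar r$ is ramified at all multiplicative places, and it is irreducible after adjoining $\mu_p$. The minimal flat deformation problem is then formally smooth at every place. By the Taylor--Wiles method, its universal ring is the localised Hecke algebra of weight two and of the level of $E$ (\cite[Theorem 0.2]{Fuj}, \cite{Dia}; see \cite{KP} for effective bounds). This level is independent of $p$. So for large $p$ there are no congruences, the Hecke algebra is the ring of Witt vectors of $k$, and the tangent space vanishes.
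\end{proof}

\section{The Hirzebruch--Zagier classes and their localisations}

\subsection{Admissible primes and Shimura varieties}

\begin{definition}
A prime $q$ of $F$ is \emph{admissible} if its norm is a prime $\ell\notin\Sigma\cup\{p\}$, it is inert in $L$, and
\begin{enumerate}
\item $\Frob_q$ has eigenvalues $1,-1,a,a^{-1}$ on $W$, with $a^2\ne1$;
\item $\Frob_q$ has eigenvalues $1,\ell$ on $\bar r$, and $\ell^{4m_\rho}\not\equiv1\pmod p$.
\end{enumerate}
We then fix a non-zero vector $x_q\in W$ fixed by $\Frob_q$. We say that $q$ is \emph{semisimple for} a finite $R$-module $M$ if $r$ modulo the annihilator of $M$ is unramified at $q$ and $\Frob_q$ has order prime to $p$ on it.
\end{definition}

For each admissible $q$, embed the quaternion division algebra over $F_q$ in $D_{L,q}=M_2(L_q)$ so that its maximal order lies in $M_2(\cO_{L_q})$. Let $\Pi_q$ be a uniformiser of it. The letter $n$ will denote a product of admissible primes with distinct residue characteristics. We call $n$ even or odd according to the number of its factors. Let $\B_n\subset\hat D_L$ be the subalgebra equal to these division algebras at $n$ and to $\hat D$ elsewhere, and put $U_n=U\cap\B_n^\times$.

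If $n$ is even, then $\B_n$ comes from a totally definite algebra $D_n$ with $D_n\otimes L\cong D_L$. We get a finite set $\Sh_n$ of level $U_n$ and a map $\iota_n\colon\Sh_n\to\Sh_L$, which is part of a $\B_n^\times$-equivariant map of towers. Let $M_n$ be the $\chi$-part of the $k$-valued functions on $\Sh_n$, localised at $\fm$. For $h\in M_L[\fn]$, define the \emph{period}
\[
\phi_n(h)=(h\circ\iota_n)_\fm\in M_n .
\]
Proposition \ref{prop:transfer} says that $\phi_1(h_0)\ne0$.

If $n$ is odd, then $\B_n$ comes from an algebra $B_n$ split at exactly one real place, which we fix once and for all. The algebra $B_n\otimes L$ is independent of $n$ and is split at two real places. We get a Shimura curve $X_n$ of level $U_n$, a Shimura surface $S$ of level $U$, and a morphism
\[
j_n\colon X_n\longrightarrow S
\]
of smooth projective varieties over $F$. It is again part of a $\B_n^\times$-equivariant map of towers. \emph{All cohomology groups of $X_n$ and $S$ with coefficients in $k$, and all spaces of $k$-valued functions, are understood to be replaced by their $\chi$-parts.}

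The next lemma identifies the maps that $j_n$ induces on special fibres.

\begin{lemma}\label{lem:rigid}
Let $n$ be even and $\ell\notin\Sigma\cup\{p\}$. Consider a map between the prime-to-$\ell$ towers over $\Sh_n$ and $\Sh_L$ that is equivariant for the prime-to-$\ell$ part of $\B_n^\times$. It is the composite of $\iota_n$ with a central translation and possibly, if $n$ has a factor $q\mid\ell$, with translation by $\Pi_q$.
\end{lemma}

\begin{proof}
Choose base points so that $D_n\subset D_L$. The two towers are homogeneous spaces. Modulo the centres, the stabilisers of the base points are $\Gamma=D_n^\times\cap U_{n,\ell}$ and $\Gamma_L=D_L^\times\cap U_\ell$. Suppose the base point maps to the class of a prime-to-$\ell$ adele $\gamma$. Then $\gamma\Gamma\gamma^{-1}$ lies in $\Gamma_L$ times the centre, so its commutators lie in $\Gamma_L$.

The commutators of $\Gamma$ generate the $F$-algebra $D_n$, so $\gamma D_n\gamma^{-1}\subset D_L$. By Skolem--Noether, $\gamma=\delta z$ with $\delta\in D_L^\times$ and $z$ central. The map is therefore $x\mapsto zx\delta_\ell^{-1}$. Now $\Gamma$, and by density $U_{n,\ell}$, fixes the translate by $\delta_\ell^{-1}$ of the standard vertex in the tree at each place of $L$ above $\ell$. The standard vertex is the only fixed one, except at $q\mid n$, where its translate by $\Pi_q$ is fixed as well.
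\end{proof}

\subsection{Reduction at an admissible prime}\label{ss:red}

Let $q\mid\ell$ be admissible. We recall three standard descriptions of geometric special fibres. Each is equivariant for the prime-to-$\ell$ Hecke action.

(a) The surface $S$ has a smooth projective canonical model $\cS$ over $\cO_q$. Its supersingular locus is the union of two Goren--Oort divisors $\cZ_1,\cZ_2$. Each is a disjoint union of projective lines of self-intersection $-2\ell$, indexed by $\Sh_L$. They meet transversally along the Shimura set of Iwahori level at $q$, each line containing $\ell^2+1$ intersection points. The intersection matrix is
\begin{equation}\label{eq:intS}
\begin{pmatrix}-2\ell&T'\\T''&-2\ell\end{pmatrix},\qquad T'T''=T_q^2\langle q\rangle^{-1}.
\end{equation}
The element $\Frob_q^2$ acts on the index sets through $\langle q\rangle^{\pm1}$. See \cite[\S\S5--7]{TX16} and \cite{TX19}.

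(b) If $n$ is odd and $q\mid n$, then $X_n$ has a regular semistable model $\cX_n$, by \v Cerednik--Drinfeld \cite{BZ}. Its special fibre consists of two families of projective lines, each indexed by $\Sh_{n/q}$. The intersection matrix has the shape \eqref{eq:intS}, with $\ell+1$ in place of $2\ell$ and with the Hecke operators of $F$. Again $\Frob_q^2$ acts on the dual graph by a central translation.

(c) If $n$ is odd and prime to $\ell$, then $X_n$ has a smooth model $\cX_n$. Its supersingular points are indexed by $\Sh_{nq}$, and $\Frob_q^2$ acts on them by a central translation \cite{Car86}.

\begin{lemma}\label{lem:extend}
In cases {\rm(b)} and {\rm(c)}, $j_n$ extends to a finite morphism $\cX_n\to\cS$. In case {\rm(c)}, the preimage of $\cZ_1\cup\cZ_2$ is the set of supersingular points. In case {\rm(b)}, the two families of lines map to $\cZ_1$ and $\cZ_2$ respectively, for a suitable numbering, and each line maps with degree one onto a line.
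\end{lemma}

\begin{proof}
Take an imaginary quadratic field $K_0$ in which $\ell$ splits. Over the strict henselisation, the connected components of $\cX_n$ and $\cS$ are those of moduli spaces of abelian varieties with an action of $B_n\otimes_\Q K_0$, respectively $(B_n\otimes L)\otimes_\Q K_0$ \cite{Car86,BZ,TX16}. The map $j_n$ is the Serre tensor construction along an inclusion of maximal orders. So it extends. It is finite because the Hodge bundles are ample, and it preserves slopes. This proves the assertion in case (c).

In case (b), special formal modules are isoclinic, so each line maps onto a component of $\cZ_1\cup\cZ_2$. By equivariance, each family maps into a single $\cZ_i$. If both mapped into the same one, each connected component of the special fibre of $\cX_n$ would map into a single line. The prime-to-$\ell$ tower over $X_n$ would then be totally split, which is false.

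Finally, $j_n^*K_S$ and $2K_{X_n}$ have the same degree, as one sees from the complex uniformisation. By adjunction, $K_\cS$ has degree $2(\ell-1)$ on each line of $\cZ_i$, and $K_{\cX_n}$ has degree $\ell-1$ on each line of $\cX_n$. Summing over the lines shows that all the degrees are one.
\end{proof}

Admissible primes exist by Lemma \ref{lem:asai} and Assumption \ref{ass:p}(3),(4). Put $\Lambda=H^2(\bar S,k)_\fn$.

\begin{prop}\label{prop:coh}
\begin{enumerate}
\item $H^b(\bar S,k)_\fn=0$ for $b\ne2$.
\item $\Lambda[\fn]=W\otimes\mathcal I$, where $\mathcal I=\Hom_{G_F}(W,\Lambda[\fn])$.
\item Let $q$ be admissible, let $\mathrm{cl}\colon M_L^2\to\Lambda$ be the cycle class map of $\cZ_1$ and $\cZ_2$, and let $\deg\colon\Lambda\to M_L^2$ be given by the degrees on their lines. Then $\deg\circ\,\mathrm{cl}$ is bijective, and the image of $\mathrm{cl}$ contains every vector fixed by $\Frob_q$.
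\end{enumerate}
\end{prop}

\begin{proof}
Let $q$ be admissible. Modulo $\fn$ we have $\langle q\rangle=\ell^{-2}$ and $T_q^2\langle q\rangle^{-1}=\ell^2(a+a^{-1})^2$.

(1) Degrees $0$ and $4$ are Eisenstein. The divisor $\cZ=\cZ_1+\cZ_2$ has degree $(\ell-1)^2>0$ on each of its lines. By the Hodge index theorem, its preimage in any connected \'etale cover of a component of the special fibre is connected. Hence $H^1(\bar S,k)$ injects into $H^1(\cZ,k)$. The latter is the cokernel of the degeneracy map from two copies of the forms of level $U$ to the forms of Iwahori level at $q$.

After localising at $\fn$, the degeneracy map is injective. Indeed, its composite with its adjoint has determinant $(\ell^2+1)^2-T_q^2\langle q\rangle^{-1}$, which is a unit because $a^2\ne\ell^{\pm2}$. For the same reason there are no forms new at $q$ in characteristic zero, so the source and target have the same dimension. Thus $H^1(\bar S,k)_\fn=0$. The same argument for the dual ideal gives the vanishing in degree $3$.

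(2) By (1), $\Lambda$ is the reduction of a lattice in a sum of representations $\As(r_\pi)$, all residually isomorphic to $W$. Let $\mathbb T$ be the Hecke algebra of this lattice and $r_{\mathbb T}$ its Galois representation. As $W$ is absolutely irreducible, $\As(r_{\mathbb T})$ maps $\mathbb T[G_F]$ onto $M_4(\mathbb T)$, and the kernel kills the lattice. So the lattice is the tensor product of $\As(r_{\mathbb T})$ with a $\mathbb T$-module. This gives (2).

(3) The composite is given by \eqref{eq:intS}, whose determinant is $-\ell^2(a-a^{-1})^2\ne0$ modulo $\fn$. By Matsushima's formula and Jacquet--Langlands, $\dim\Lambda=4\dim M_L$. On the image of $\mathrm{cl}$, the only eigenvalue of $\Frob_q^{-2}$ is the value of $\ell^2\langle q\rangle^{\pm1}$, which is $1$ or $\ell^4$. It cannot be $\ell^4$, since this is not an eigenvalue on $W$. So the image lies in the generalised eigenspace of $\Frob_q^2$ for the eigenvalue $1$. Both spaces have dimension $2\dim M_L$, so they are equal.
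\end{proof}

\subsection{The classes}

For odd $n$, put $H_n=H^1(\bar X_n,k)_\fm$. As in Proposition \ref{prop:coh}(2), we have $H_n=r\otimes_RN_n$ for a finite $R$-module $N_n$. By Hochschild--Serre,
\[
H^2(S,W^\vee)_\fn=\Hom_{G_F}(W,\Lambda),\qquad H^2(X_n,W^\vee)_\fm=H^1(F,\Hom(W,H_n)).
\]

\begin{definition}
For $i\in\mathcal I$, the \emph{Hirzebruch--Zagier class} is
\[
\kappa_n(i)=(j_n^*\,i)_\fm\in H^1(F,\Hom(W,H_n)).
\]
\end{definition}

Let $K$ be an extension of $F$ and $x\in W^{G_K}$. Then $i(x)$ lifts uniquely to a class $\xi\in H^2(S_K,k)_\fn$, and
\begin{equation}\label{eq:eval}
\kappa_n(i)(x)=(j_n^*\xi)_\fm\quad\text{in}\quad H^2(X_{n,K},k)_\fm=H^1(K,H_n).
\end{equation}
If $K$ is a local field over which $S$ has good reduction, the same spectral sequence shows that $\xi$ extends to the integral model.

\begin{lemma}\label{lem:unr}
The class $\kappa_n(i)$ is unramified at every finite place $u\nmid pn$ not above $\Sigma$.
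\end{lemma}

\begin{proof}
Both varieties have good reduction at $u$. Work over the strict henselisation. The map $j_n$ extends to the smooth model of $X_n$ away from finitely many closed points. So $j_n^*\xi$ extends to the whole model by purity. The $H^2$ of that model is $H^2(\bar X_n,k)$, which vanishes at $\fm$.
\end{proof}

\subsection{Computations: the inert primes}

For an admissible prime $q$, let $F'$ be an unramified extension of $F_q$, of degree prime to $p$, that contains $\mu_p$ and over which the components and points of \S\ref{ss:red} are rational. It exists because central translations have order prime to $p$, by Assumption \ref{ass:p}(3).

\begin{prop}[First reciprocity law]\label{prop:first}
Let $n$ be even and $t\in R$. Let $q$ be admissible, of residue characteristic prime to $n$, and semisimple for $M_n$. If $t\phi_n(h)\ne0$ for some $h\in M_L[\fn]$, then $t\kappa_{nq}(i)$ is ramified at $q$ for some $i\in\mathcal I$.
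\end{prop}

\begin{proof}
Work over the strict henselisation at $q$, with fraction field $K$, and write $\cX=\cX_{nq}$. By proper base change, $H^2(\cX,k)$ is the space of functions on the set of lines, via degrees. By the localisation sequence, the kernel of $H^2(\cX,k)\to H^2(X_{nq,K},k)$ is the image of the intersection matrix.

Since $q$ is semisimple for $M_n$, the operator $T_q^2\langle q\rangle^{-1}$ acts on $M_n$ as the scalar $(\ell+1)^2$. As $\ell+1$ is invertible, the map $b\mapsto(b,0)$ identifies $M_n$ with the cokernel of the intersection matrix at $\fm$. We obtain an $R$-linear injection
\[
\partial\colon M_n\hookrightarrow H^2(X_{nq,K},k)_\fm=H^1(I_q,H_{nq}).
\]
By Proposition \ref{prop:coh}(3), there is $\xi\in\Lambda[\fn]$ with $\deg\xi=(h,0)$. By Lemmas \ref{lem:extend} and \ref{lem:rigid}, the degree function of $j_{nq}^*\xi$ is a non-zero multiple of $(h\circ\iota_n,0)$. Write $\xi=\sum_s i_s(x_s)$ with $i_s\in\mathcal I$ and $x_s\in W$. By \eqref{eq:eval}, $\sum_st\kappa_{nq}(i_s)(x_s)$ is a non-zero multiple of $\partial(t\phi_n(h))\ne0$.
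\end{proof}

\begin{prop}[Second reciprocity law]\label{prop:second}
Let $n$ be odd and $t\in R$. Let $q$ be admissible, of residue characteristic prime to $n$. If $t\kappa_n(i)(x_q)\neq0$ in $H^1(F_q,H_n)$ for some $i\in\mathcal I$, then $t\phi_{nq}(h)\ne0$ for some $h\in M_L[\fn]$.
\end{prop}

\begin{proof}
Restriction to $F'$ is injective. By Proposition \ref{prop:coh}(3), we have $i(x_q)=\mathrm{cl}(h_1,h_2)$ with $h_1,h_2\in M_L[\fn]$. By uniqueness of the lift, this equality also holds in the cohomology of the special fibre over the residue field of $F'$.

The pullback of $\cZ_s$ to the special fibre of $\cX_n$ is a Hecke-invariant divisor supported on the supersingular points. It is therefore a multiple $m_s$ of their sum. If $m_s\ne0$, sending a supersingular point to the line of $\cZ_s$ through its image gives an equivariant map $\iota^{(s)}\colon\Sh_{nq}\to\Sh_L$. So $\kappa_n(i)(x_q)$ is the image of $\sum_sm_s(h_s\circ\iota^{(s)})_\fm$ under the $R$-linear cycle class map $M_{nq}\to H^1(F',H_n)$. By Lemma \ref{lem:rigid}, each $(h_s\circ\iota^{(s)})_\fm$ is a multiple of $\phi_{nq}(h_s)$ or of its translate by $\Pi_q$. The result follows.
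\end{proof}

Now let $q\mid n$. Choose a Frobenius element at $q$ and an eigenbasis $e^+,e^-$ of $r$, with eigenvalues lifting $\ell$ and $1$. The cohomology of the dual graph is a submodule of $H_n$. Inertia acts trivially on it and on the quotient. On each of the two, $\Frob_q^2$ has a single eigenvalue, and the ratio of these eigenvalues is $\ell^2$. So this submodule is
\[
H_n^+=e^+\otimes N_n,
\]
and $G_{F'}$ acts trivially on $H_n/H_n^+$.

\begin{lemma}\label{lem:ordq}
For $q\mid n$, the class $\kappa_n(i)(x_q)$ vanishes in $H^1(F',H_n/H_n^+)$.
\end{lemma}

\begin{proof}
By \eqref{eq:eval} and Lemma \ref{lem:extend}, the class extends to the regular proper model $\cX_n$ over $\cO_{F'}$. The Brauer group of this model vanishes, so the class is a $k$-linear combination of Kummer classes of points of the Jacobian. The Jacobian is a quotient of a split torus over $F'$. Hence Kummer classes come from the $p$-torsion of the torus, which corresponds to $H_n^+$.
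\end{proof}

\subsection{Computations: the split prime}\label{ss:p}

Fix an odd $n$ and a place $v\mid p$ of $F$. Write $X=X_n$ and $I=I_v$. This subsection proves the following result.

\begin{prop}\label{prop:p}
Let $i\in\mathcal I$ and $x\in W$, and put $c=\kappa_n(i)(x)\in H^1(I,H_n)$.
\begin{enumerate}
\item Let $H'\subset H_n$ be an $I$-submodule, and let $c'\in H^1(I,H')$ map to $c$. Then every $I$-invariant linear form $H'\to k$ sends $c'$ to zero in $H^1(I,k)$.
\item If $x$ is an eigenvector of $\Frob_v$ with eigenvalue different from $\pm1$, then $J_vc=0$.
\end{enumerate}
\end{prop}

Let $K=\breve\Q_p$, so that $G_K=I$. Put $e=p^2-1$ and $K'=K(\varpi)$, where $\varpi^e=-p$. Let $\tau(\sigma)=\sigma(\varpi)/\varpi\in\F^\times$, so that $\omega=\tau^{p+1}$ on $I$.

\subsubsection*{The models}
Let $\mathcal C$ be the normalisation of Drinfeld's formal upper half plane in its first covering, over $\cO_{K'}$. Here we include the components of all heights. The following description is due to Teitelbaum \cite{Tei} (see also \cite{Pan}). It follows from Raynaud's equations $x_0^p=\Pi_0x_1$ and $x_1^p=\Pi_1x_0$ on putting $y=x_0/\varpi$ or $y=x_1/\varpi$.

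The formal scheme $\mathcal C$ has nodes of the form $st=\varpi^{p-1}$. Over each vertex of the tree, its special fibre is the smooth projective curve
\[
y^{e}=(z-z^p)^{p-1}.
\]
This is a disjoint union of $p-1$ copies of the Hermitian curve $C$, whose Jacobian is superspecial. The covering group $\F_{p^2}^\times$ and the inertia group act on $y$ by the character $\theta\tau^{-1}$. Here $\theta$ is a fundamental character or the inverse of one, and it is replaced by $\theta^p$ at the adjacent vertices. The subgroup $\mu_{p+1}\subset\F_{p^2}^\times$ preserves each component and fixes the nodes.

Let $\{a\}\in[0,p]$ be the residue of $a$ modulo $p+1$. The eigensheaf of $y^a$ on the $z$-line is $\cO(-\{a\})$. Hence the character $(\theta\tau^{-1})^a$ occurs
\begin{equation}\label{eq:table}
\begin{gathered}
\text{in $H^0(\cO)$ and $H^1(\Omega^1)$ only if $\{a\}=0$;}\\
\text{in $H^1(\cO)$ with multiplicity $\max(\{a\}-1,0)$;}\\
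\text{in $H^0(\Omega^1)$ with multiplicity $\max(\{-a\}-1,0)$.}
\end{gathered}
\end{equation}

The algebra $B_n$ ramifies at $v$, and $B_n\otimes L$ ramifies at both places above $v$. By $p$-adic uniformisation (\cite[\S5]{Var}, \cite{BZ}), $X_{K'}$ and $S_{K'}$ have projective models $\cX$ and $\cS$ whose completions are unions of quotients of $\mathcal C$ and of $\mathcal C\times\mathcal C$. The quotients are taken by arithmetic subgroups of totally definite quaternion algebras split above $v$. The uniformisation respects the Hecke operators, the Weil group, and the covering group $\Delta=\F_{p^2}^\times$, respectively $(\F_{p^2}^\times)^2$.

By neatness, the stabiliser of a point consists of central units. By \eqref{eq:units} and Assumption \ref{ass:p}(1), these have odd order modulo each place above $p$. An element of $\F_p^\times$ of odd order that preserves a component is trivial, because $\F_p^\times\cap\mu_{p+1}=\{\pm1\}$. So $\cX$ and $\cS$ are \'etale locally $\mathcal C$ and $\mathcal C\times\mathcal C$.

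Let $Y_X$ and $Y_S$ be the special fibres. Their normalisations $\tilde Y_X$ and $\tilde Y_S$ are disjoint unions of copies of $C$ and of $C\times C$. Since $Y_S$ contains no rational curve and $\cX$ has only rational double points, $j_n$ extends to a morphism $\cX\to\cS$.

Each factor of $\chi$ above $v$ has the form $\theta^a$ with $a\in\{\pm1,\pm p\}$, and its $(p+1)$-st power is $\omega\circ\Nrd$. By our normalisation, $I$ acts on the function $\omega\circ\Nrd$ in $H^0$ through $\omega$ for $X$ and through $\omega^2$ for $S$. On the other hand, the character $\theta^{a(p+1)}$ occurs in $H^0(\cO)$ together with $\omega^{-a}$. As $p>5$, this forces $a\in\{-1,-p\}$ in every factor.

Accordingly, let $\epsilon\in\Z_p[\Delta]$ be the idempotent cutting out $\{\theta^{-2},\theta^{-2p}\}$ for $X$, and $\{\theta^{-1},\theta^{-p}\}\times\{\theta^{-1},\theta^{-p}\}$ for $S$. It acts as the identity on $\chi$-parts. Let $\epsilon'$ be the product of $\epsilon$ and the projector onto the $\omega$-eigenspace of $\Gal(K'/K)$. On $Y=Y_X$ or $Y_S$, let $\Omega^a$ denote the logarithmic differentials, and let $B^a$ and $\nu^a$ be the subsheaves of exact forms and of sums of products of forms $d\log$.

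\begin{lemma}\label{lem:hodge}
We have $\epsilon H^b(Y,\Omega^a)=\epsilon H^b(\tilde Y,\Omega^a_{\tilde Y})$.
\begin{enumerate}
\item For $S$, this vanishes unless $a+b=2$. For $a=0,1,2$, the group $I$ acts on it through $\tau^2,\tau^{p+1},\tau^{2p}$ respectively.
\item For $X$, it vanishes unless $a+b=1$, and only the characters $\tau^2$ and $\tau^{2p}$ of $I$ occur. Each vertex contributes a line to the $\tau^{2p}$-part of $\epsilon H^1(Y,\cO)$.
\end{enumerate}
\end{lemma}

\begin{proof}
The natural maps $\Omega^a\to\Omega^a_{\tilde Y}(\log)\leftarrow\Omega^a_{\tilde Y}$ are injective. Their cokernels are built from sheaves on the boundary strata. On each such stratum, one of the groups $\mu_{p+1}$ acts trivially on the stratum and on logarithmic forms. The characters in $\epsilon$ are non-trivial on that group, which proves the first assertion.

By \eqref{eq:table}, the character $\theta^{-1}$ occurs only in $H^1(\cO)$, together with $\tau$. The character $\theta^{-p}$ occurs only in $H^0(\Omega^1)$, together with $\tau^p$. The K\"unneth formula gives (1). Part (2) is \eqref{eq:table} for the exponents $-2$ and $-2p$.
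\end{proof}

\subsubsection*{Nearby cycles}
Let $\Psi^b$ be the restriction to $Y$ of the $b$-th derived direct image of $\mu_p^{\otimes b}$ from the generic fibre over $K'$. By Bloch--Kato \cite[\S1]{BK} and Hyodo \cite{Hyo}, for $b=1,2$ it has a decreasing filtration $U^m$ with $U^{p(p+1)}=0$. The graded pieces are as follows.
\begin{itemize}
\item $\gr^0$ is an extension with pieces $\nu^b$ and $\nu^{b-1}$.
\item If $p\nmid m$, then $\gr^m\cong\Omega^{b-1}$.
\item If $p\mid m$ and $m>0$, then $\gr^m$ is an extension with pieces $B^b$ and $B^{b-1}$.
\end{itemize}
The action of $I$ on $\gr^m$ is the natural one twisted by $\tau^m$. For $m>0$, the sheaf $U^m\Psi^1$ is the image of $1+\varpi^m\cO$.

We add two remarks on this statement. For $p\nmid m$, Hyodo gives two pieces, $\Omega^{b-1}/B^{b-1}$ and $B^{b-1}$. They form $\Omega^{b-1}$, because $\gr^m$ injects into its restriction to the smooth locus, where \cite{BK} applies. Also, \cite{Hyo} assumes semistability, and our models become semistable after a toric modification. The derived direct image along such a modification preserves the sheaves $\Omega^a$, hence also $B^a$ and $\nu^a$ by the Cartier isomorphism. So the description descends to $Y$.

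We will use the exact sequences
\begin{equation}\label{eq:AS}
0\to\nu^0\to\cO\to\cO\to0,\qquad
0\to\cO\to\cO\to B^1\to0,\qquad
0\to\nu^1\to\Omega^1\xrightarrow{C^{-1}-1}\Omega^1/B^1\to0,
\end{equation}
in which $C^{-1}$ is the inverse Cartier operator. Fixing a primitive $p$-th root of unity, we regard the class $\xi$ of \eqref{eq:eval} as an element of $\epsilon'H^2(S_{K'},\mu_p)\otimes k$.

\begin{lemma}\label{lem:surface}
The image of $\xi$ in $H^0(Y_S,\Psi^2)\otimes k$ is zero, so $\xi$ determines a class $\bar\xi\in\epsilon'H^1(Y_S,\Psi^1)\otimes k$. Under the hypothesis of Proposition \ref{prop:p}(2), the image of $\bar\xi$ in $H^1(Y_S,\Psi^1/U^p)\otimes k$ is zero.
\end{lemma}

\begin{proof}
The image of $\xi$ lies in the $\omega^2$-eigenspace of $\epsilon H^0(\Psi^2)\otimes k$. Suppose that this eigenspace has a non-zero element, with leading term in $\gr^m$. By Lemma \ref{lem:hodge}, $\epsilon H^0(\cO)=\epsilon H^0(\Omega^1)=0$. So the leading term is a section of $\nu^2$ or $B^2$, and $p\mid m$. Comparing the actions of $I$ gives $\tau^{m+2p}=\tau^{2p+2}$, that is, $m\equiv2\pmod e$. As $0\le m<p(p+1)$, we get $m\in\{2,p^2+1\}$, which contradicts $p\mid m$.

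We turn to the second assertion. For $0<m<p$ we have $\gr^m\Psi^1=\cO$, and $\epsilon H^1(\cO)=0$. Moreover $\epsilon'$ kills all the cohomology of $\cO$, hence of $\nu^0$ and $B^1$. Using \eqref{eq:AS} and Lemma \ref{lem:hodge}, we obtain
\[
\epsilon'H^1(Y_S,\Psi^1/U^p)\hookrightarrow\epsilon'H^1(Y_S,\nu^1)=\epsilon'H^1(\tilde Y_S,\nu^1).
\]
The last group is the fixed space of a $p$-linear endomorphism of $\epsilon'H^1(\tilde Y_S,\Omega^1)$. So its $\F_p$-dimension is at most the $\F$-dimension of that space. It contains $\epsilon'\NS(\tilde Y_S)/p$. This subgroup has at least that dimension, because the N\'eron--Severi group of the supersingular surface $C\times C$ spans its rational crystalline $H^2$. Hence
\[
\epsilon'H^1(\tilde Y_S,\nu^1)=\epsilon'\NS(\tilde Y_S)/p.
\]

Let $\varphi$ be a Frobenius element of the Weil group at $v$. We compute the action of $\varphi^2$ on $\NS(\tilde Y_S)$ in $\ell$-adic cohomology, for a prime $\ell\ne p$. As in Lemma \ref{lem:hodge}, the boundary strata do not contribute to $\chi$-parts. So the $\chi$-part of $\NS(\tilde Y_S)\otimes\bar\Q_\ell$ is the $\chi$-part of $H^2(\bar S,\bar\Q_\ell(1))$.

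Let $\pi$ contribute to this space. At each of the two places above $v$, it corresponds to a supercuspidal representation of depth zero. By local--global compatibility, $r_\pi$ is there induced from the unramified quadratic extension. So $\varphi$ has trace zero on it, and $\varphi^2$ acts as $-\det r_\pi(\varphi)$. It follows that $\varphi^2$ acts on $\As(r_\pi)(1)$ as the value at $\varphi$ of the restriction to $\mathbb A_F^\times$ of the central character of $\pi$.

If $\pi$ is congruent to $\fn$, this value reduces to $\omega(\varphi)^2$, because $\det\varrho|_{\mathbb A_F^\times}=1$. Therefore $\varphi^2$ is unipotent on the $\chi$-part of $(\NS(\tilde Y_S)\otimes\mu_p^{-1}\otimes k)_\fn$. But $\xi$ is an eigenvector of $\varphi^2$ with eigenvalue different from $1$, so its image there is zero.
\end{proof}

\subsubsection*{The curve}
The idempotent $\epsilon$ kills the homology of the dual graph of $Y_X$. So the $\epsilon$-part of the $p$-divisible group of the Jacobian of $X$ extends to a formal $p$-divisible group $\cJ$ over $\cO_{K'}$, with superspecial reduction. Put
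\[
A=\epsilon'\cJ(\cO_{K'})\subset\Pic\cX,
\]
and let $A_m\subset A$ consist of the bundles that are trivial modulo $\varpi^m$. Then $\gr^mA$ is the $\tau^{p+1-m}$-part of $\epsilon H^1(Y_X,\cO)$. By Lemma \ref{lem:hodge}, it vanishes unless $m\equiv p-1$ or $m\equiv p^2-p\pmod e$.

\begin{lemma}\label{lem:kummer}
The class $c|_{K'}$ is the Kummer class of some $P\in A\otimes k$. Under the hypothesis of Proposition \ref{prop:p}(2), one can take $P\in A_p\otimes k$.
\end{lemma}

\begin{proof}
By Lemma \ref{lem:surface}, $j_n^*\xi$ has zero image in $H^0(Y_X,\Psi^2)\otimes k$. As $H^2(Y_X,\F_p)=0$, it is determined by its image $j_n^*\bar\xi$ in $\epsilon'H^1(Y_X,\Psi^1)\otimes k$. By Lemma \ref{lem:hodge} and \eqref{eq:AS}, $\epsilon'$ kills all the cohomology of $\gr^0\Psi^1$.

The first Chern class gives a filtered map $A\to\epsilon'H^1(Y_X,\Psi^1)$. It is surjective, since $H^1(\cO)\to H^1(\gr^m\Psi^1)$ is surjective on a curve for every $m>0$. It identifies $A/A_p$ with $\epsilon'H^1(Y_X,\Psi^1/U^p)$, since $\gr^m\Psi^1=\cO$ for $0<m<p$ and $\epsilon H^0(\cO)=0$. Both assertions now follow from Lemma \ref{lem:surface}, after projecting to the $\chi$-part at $\fm$.
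\end{proof}

\begin{lemma}\label{lem:formal}
We have $A_{p^2-p+1}\subset pA$.
\end{lemma}

\begin{proof}
Choose coordinates $X_s$ on $\cJ$ that diagonalise the semilinear action of $\Gal(K'/K)$, twisted by the Teichm\"uller lift of $\omega^{-1}$. Then $A$ consists of the points with $X_s\in\varpi^{m_s}\cO_K$, where $m_s\in\{p-1,p^2-p\}$. Because the reduction is superspecial,
\[
[p](X)\equiv pX\pmod{p(X)^2+\varpi(X)^p+(X)^{p^2}}.
\]
So $[p]$ maps $A=A_{p-1}$ into $A_{p^2-p+1}=A_{e+p-1}$. The induced map $\gr^{p-1}A\to\gr^{e+p-1}A$ is an additive polynomial map between $\F$-vector spaces of the same dimension. Its differential is invertible, so it is surjective. The next step of the filtration is $A_{e+p^2-p}$. This equals $pA_{p^2-p}$, because the formal logarithm is an isomorphism on points of valuation greater than $1/(p-1)$.
\end{proof}

\begin{proof}[Proof of Proposition \ref{prop:p}]
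Restriction from $K$ to $K'$ is injective on the cohomology groups in question.

(1) By restricting scalars to $\F_p$, we may assume that $H'\subset\cJ[p](-1)^s$ for some $s$ and that the linear form is a surjection onto $\F_p$. Let $\mathcal H$ be the closure of $H'(1)$ in $\cJ[p]^s$. By Lemma \ref{lem:kummer}, the torsor defined by $c'$ embeds over $K'$ in the generic fibre of the finite flat torsor $[p]^{-1}(P)$. Its closure is a torsor under $\mathcal H$. The linear form gives a quotient $\mathcal G$ of $\mathcal H$ which is a model of $\mu_p$. By Oort--Tate,
\[
\mathcal G=\operatorname{Spec}\cO_{K'}[u]\big/\big(((1+\varpi^bu)^p-1)/\varpi^{pb}\big)\qquad\text{for some }0\le b\le p+1 .
\]
The generic fibre of a $\mathcal G$-torsor is the Kummer class of an element of $1+\varpi^{pb}\cO_{K'}$.

If $b\le1$, the Lie algebra of the special fibre of $\mathcal G$ is a line on which $I$ acts by $\tau^b$. But this special fibre is an equivariant subquotient of that of $\cJ[p]^s$. The latter is an extension of two sums of copies of $\alpha_p$, whose Lie algebras are that of $\cJ^s$ and its Frobenius twist. Only $\tau^2$ and $\tau^{2p}$ occur in these. Hence $b\ge2$, and the image of $c'$ is represented by an element of $1+\varpi^{2p}\cO_{K'}$.

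On the other hand, $H^1(K,\F_p)$ is the $\omega$-eigenspace of $K'^\times/p$. The graded piece of $K'^\times/p$ at level $m$, for $0\le m<p(p+1)$, has character $\tau^m$, and higher levels vanish. So a non-zero element of this eigenspace has level exactly $p+1<2p$. Therefore the image of $c'$ is zero.

(2) We have $A_p=A_{p^2-p}$. By Lemmas \ref{lem:kummer} and \ref{lem:formal}, $c|_{K'}$ lies in the image of the $\chi$-part $Q$ of $(\gr^{p^2-p}A\otimes k)_\fm$. It suffices to show that $J_vQ=0$.

By Lemma \ref{lem:hodge}(2), each vertex contributes one line to $\gr^{p^2-p}A$. The stabiliser $\GL_2(\Z_p)$ of the vertex acts on this line through a character of the determinant. Thus $Q$ is a sum of spaces of mod $p$ automorphic forms on the definite algebra uniformising $X$, whose type at $v$ is such a character. These spaces lift to characteristic zero.

Let $\pi$ be an eigenform in the lift. Then $\pi_v$ is a tame twist of an unramified representation. By local--global compatibility \cite{Kis}, $r_\pi|_{G_{F_v}}$ is a tame twist of a crystalline representation of weight two. Its reduction is reducible, so it is a twist of an ordinary representation. Thus $I$ acts by $\left(\begin{smallmatrix}\tilde\omega^b&*\\0&\tilde\omega^b\chi_{\rm cyc}^{-1}\end{smallmatrix}\right)$, where $\tilde\omega$ is the Teichm\"uller lift of $\omega$. Comparison with $\bar r$ gives $\tilde\omega^b=\tilde\omega$. Hence
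\[
\big(r_\pi(\sigma)-\tilde\omega(\sigma)\big)\big(r_\pi(\sigma')-\tilde\omega\chi_{\rm cyc}^{-1}(\sigma')\big)=0\qquad(\sigma,\sigma'\in I).
\]
This identity holds for all $\pi$, hence over the reduced Hecke algebra. Reducing it modulo $p$ shows that $J_v$ kills $Q$.
\end{proof}

\section{The Selmer group}

\subsection{Local conditions}

At the places above $\Sigma$ we have $H^1(F_u,V)=0$, by Assumption \ref{ass:p}(4) and local duality.

Let $v\mid p$, and let $\bar r^-$ be the unramified quotient of $\bar r|_{G_{F_v}}$. Define $H^1_{\ord}(F_v,V)$ as the kernel of the map to $H^1(F_v,\Hom(W,\bar r^-))$. By Assumption \ref{ass:p}(2), no constituent of $V|_{G_{F_v}}$ is trivial or cyclotomic. So $H^1_{\ord}(F_v,V)$ has dimension $4$ and is its own annihilator. For the same reason, a class lies in it as soon as its image in $H^1(I_v,\Hom(W,\bar r^-))$ vanishes.

Let $q$ be admissible. Then $V|_{G_{F_q}}$ contains each of $k$ and $k(1)$ exactly once, both inside $\Hom(kx_q,\bar r)$. So
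\[
H^1(F_q,V)=H^1(F_q,k)\oplus H^1(F_q,k(1)).
\]
We call these two lines the unramified line and the ordinary line. They are isotropic and dual to each other.

Let $\Sel_n\subset H^1(F,V)$ consist of the classes that are ordinary at the places dividing $pn$ and unramified elsewhere.

\begin{lemma}\label{lem:cheb}
Let $0\ne c\in H^1(F,V)$ and let $M$ be a finite $R$-module. There are infinitely many admissible primes $q$, semisimple for $M$, at which $\loc_qc$ is unramified and non-zero.
\end{lemma}

\begin{proof}
Let $R'$ be a non-zero finite quotient of $R$ through which $R$ acts on $M$. Let $K_1$ be the field cut out by $\rho$ and by $r$ over $R'$. By Assumption \ref{ass:p}(4), some element of $\Gal(K_1/F)$ acts trivially on $W$ and as $-1$ on $r$. It is central, so $H^1(K_1/F,V)=0$. Thus $c|_{G_{K_1}}$ is non-zero, and its image spans the irreducible representation $V$.

By Lemma \ref{lem:asai} and Assumption \ref{ass:p}(3),(4), there is $\sigma\in G_F\smallsetminus G_L$ with the eigenvalues required of an admissible Frobenius element. Raising it to a suitable power of $p$, we may assume that its image in $\Gal(K_1/F)$ has order prime to $p$. Multiplying it by an element of $G_{K_1}$, we may also assume that $c(\sigma)\notin(\sigma-1)V$. Now apply Chebotarev's theorem to primes of degree one.
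\end{proof}

Since $H^0(F,V)=0$, the functor $M\mapsto H^1(F,\Hom(W,r\otimes_RM))$ is left exact on finite $R$-modules. Hence, for any ideal $\mathfrak a\subset R$,
\begin{equation}\label{eq:left}
H^1(F,\Hom(W,H_n))[\mathfrak a]=H^1(F,\Hom(W,r\otimes N_n[\mathfrak a])).
\end{equation}

\subsection{Removing the companion forms}

\begin{prop}\label{prop:companion}
For every odd $n$ and every $i\in\mathcal I$, we have $J\kappa_n(i)=0$.
\end{prop}

\begin{proof}
Fix $v\mid p$. Since $p\in\mathcal P$, there is an eigenvector $x_v\in W$ of $\Frob_v$ with eigenvalue different from $\pm1$. Let $\Sel_n^-\subset\Sel_n$ consist of the classes that vanish in $H^1(F_v,\Hom(kx_v,\bar r))$. This local condition has codimension one in $H^1_{\ord}(F_v,V)$. Let $\Sel_n^+\supset\Sel_n$ be the dual Selmer group. The Greenberg--Wiles formula gives
\[
\dim\Sel_n^+=\dim\Sel_n^-+1 .
\]
Suppose that $q$ is admissible, of residue characteristic prime to $n$, and that $\loc_q\Sel_n^+\ne0$. Pairing with $\Sel_n^+$, global reciprocity shows that every class in $\Sel^-_{nq}$ vanishes at $q$. Therefore
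\begin{equation}\label{eq:drop}
\Sel_{nq}^-=\ker\big(\loc_q\colon\Sel_n^-\to H^1(F_q,V)\big).
\end{equation}

Call an odd $n$ \emph{bad} if $J_v\kappa_n(i)\ne0$ for some $i$. Call an even $n$ \emph{bad} if $J_v\phi_n(h)\ne0$ for some $h$.

\emph{Let $n$ be even and bad.} As $\Sel_n^+\ne0$, Lemma \ref{lem:cheb} gives a prime $q$, semisimple for $M_n$, with $\loc_q\Sel_n^+\ne0$. By Proposition \ref{prop:first}, $nq$ is bad. By \eqref{eq:drop}, $\dim\Sel^-_{nq}\le\dim\Sel^-_n$.

\emph{Let $n$ be odd and bad.} Choose $i$ and $t\in J_v$ such that $t\kappa_n(i)$ is non-zero and killed by $\fm$. By \eqref{eq:left}, this class lies in $H^1(F,V)\otimes N_n[\fm]$. We claim that it lies in $\Sel_n^-\otimes N_n[\fm]$.
\begin{itemize}
\item It is unramified away from $pn$, by Lemma \ref{lem:unr}.
\item It is ordinary at each $q\mid n$, by Lemma \ref{lem:ordq}. Indeed, $G_{F'}$ acts trivially on $H_n/H_n^+$, so passing to the submodule $e^-\otimes N_n[\fm]$ is injective on $H^1(F',-)$.
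\item It is ordinary at each place above $p$. For this, apply Proposition \ref{prop:p}(1) with $H'=H_n[\fm]$. That statement also holds for $t\kappa_n(i)$, because its proof uses only that the class is a Kummer class, and Kummer classes form a Hecke submodule.
\item By Proposition \ref{prop:p}(2), its value on $x_v$ vanishes on $I_v$, with coefficients in $H_n$. No constituent of $\Hom(kx_v,H_n)$ is trivial for $G_{F_v}$. So this value vanishes on $G_{F_v}$, and it does so already with coefficients in $H_n[\fm]$.
\end{itemize}
This proves the claim.

Let $c\in\Sel_n^-$ be a non-zero coordinate of $t\kappa_n(i)$. Choose $q$, semisimple for $N_n$, with $\loc_qc\ne0$. Since $\Frob_q$ acts semisimply on $H_n$, the map $H^1(F_q,H_n[\fm])\to H^1(F_q,H_n)$ is injective. So $t\kappa_n(i)(x_q)\ne0$ in $H^1(F_q,H_n)$. By Proposition \ref{prop:second}, $nq$ is bad. By \eqref{eq:drop}, $\dim\Sel^-_{nq}<\dim\Sel^-_n$.

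Starting from a bad $n$ and alternating these two steps would give an infinite strictly decreasing sequence of dimensions. So no $n$ is bad. As $v$ was arbitrary, the proposition follows.
\end{proof}

\subsection{Proofs of the main results}

\begin{theorem}\label{thm:sel}
Suppose that $L(E,\rho,1)\ne0$ and that $p$ satisfies Assumption \ref{ass:p}. Then $\Sel_1=0$.
\end{theorem}

\begin{proof}
Suppose that $0\ne c\in\Sel_1$. By Lemma \ref{lem:cheb}, there is an admissible prime $q$, semisimple for $M_1$, with $\loc_qc\ne0$. Since $\phi_1(h_0)\neq0$, Proposition \ref{prop:first} gives $i\in\mathcal I$ such that $\kappa=\kappa_q(i)$ is ramified at $q$. By Proposition \ref{prop:companion} and \eqref{eq:left}, the class $\kappa$ has coefficients in
\[
H'=r\otimes N',\qquad N'=N_q[J].
\]
It is still ramified at $q$ as a class with these coefficients.

A generator $\gamma$ of the pro-$p$ quotient of $I_q$ acts on $H'$ by $e^+\mapsto e^+$ and $e^-\mapsto e^-+\mu e^+$, for some $\mu\in\fm$. Hence
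\[
H^1(I_q,H')=\big(H'/(\gamma-1)H'\big)(-1)=\big((e^+\otimes N'/\mu N')\oplus(e^-\otimes N')\big)(-1).
\]
The restriction of $\kappa$ to $I_q$ is a Frobenius-equivariant map from $W$ to this group. On the second summand the only eigenvalue of Frobenius is $\ell^{-1}$, which is not an eigenvalue on $W$. So the map takes values in the first summand. It follows that $\kappa$ remains ramified at $q$ when $N'$ is replaced by $N'/\mu N'$.

The ring $R$ acts on $N'/\mu N'$ through a finite quotient of $R/J$ over which $r$ is unramified outside $\Sigma\cup\{p\}$. By Lemma \ref{lem:RT}, $N'/\mu N'$ is killed by $\fm$. So some $R$-linear map $N'\to k$ sends $\kappa$ to a class $\bar\kappa\in H^1(F,V)$ that is ramified at $q$.

By Lemma \ref{lem:unr}, the class $\bar\kappa$ is unramified away from $pq$. By Proposition \ref{prop:p}(1), applied to $H'$, it is ordinary at all places above $p$. Thus the local Tate pairing of $\bar\kappa$ and $c$ vanishes at every place other than $q$. At $q$ it is non-zero, because $\bar\kappa$ is ramified and $\loc_qc$ spans the unramified line. This contradicts global reciprocity.
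\end{proof}

\begin{proof}[Proof of Theorems \ref{thm:A} and \ref{thm:B}]
Let $p$ satisfy Assumption \ref{ass:p}, and put $G=\Gal(F_\rho/F)$. As $p\nmid|G|$, we have $H^1(F,V)=\Hom_G(W,H^1(F_\rho,\bar r))$. Classes in the $p$-Selmer group of $E$ are unramified at good places away from $p$. At the places above $p$, their images in the cohomology of $\bar r^-$ are unramified. Hence
\[
\Hom_G\big(W,\Sel_p(E/F_\rho)\otimes k\big)\subset\Sel_1=0 .
\]
The place of $\bar\Q$ above $p$ was arbitrary. By the density estimate of \S\ref{ss:choice}, Theorem \ref{thm:A} follows.

Theorem \ref{thm:B} now follows from Lemma \ref{lem:P} and the descent sequence
\[
0\to E(F_\rho)/p\to\Sel_p(E/F_\rho)\to\Sha(E/F_\rho)[p]\to0 .\qedhere
\]
\end{proof}

\begin{proof}[Proof of Corollary \ref{cor:C}]
Write $\operatorname{Ind}_K^F1=1\oplus\rho$. Then $\rho$ is the standard representation of $S_5$. It is irreducible and orthogonal, with insoluble image and non-trivial determinant. Complex conjugations are double transpositions, so they have trace zero.

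Since $L(E/K,s)=L(E/F,s)L(E,\rho,s)$, the hypothesis says that $L(E,\rho,1)\ne0$. The rank of $E(K)$ exceeds that of $E(F)$ by the multiplicity of $\rho$ in $E(F_\rho)\otimes\C$, which is zero by Theorem \ref{thm:B}. For $p>5$, the group $\Sha(E/F)[p^\infty]$ is a direct summand of $\Sha(E/K)[p^\infty]$, and the complement vanishes whenever $\Sha(E/F_\rho)[p]^\rho=0$.

Finally, if $L(E/K,1)\ne0$, then both factors are non-zero at $s=1$. The group $E(F)$ is then finite by \cite{Lon,Nek12}, and so is $E(K)$.
\end{proof}

\end{document}
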